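# The C¹ Palis conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every diffeomorphism of a closed three-manifold can be C¹-approximated by a hyperbolic diffeomorphism, or by one with a homoclinic tangency or a heterodimensional cycle. In every dimension, we prove that a generic diffeomorphism far from these two bifurcations has no aperiodic classes, and that its classes with one-dimensional center are hyperbolic.

## 1. Introduction

Let $M$ be a closed manifold. A diffeomorphism is *hyperbolic* if its chain-recurrent set is hyperbolic, that is, if it satisfies Axiom A and has no cycles. Let $\mathcal N\subset\mathrm{Diff}^1(M)$ be the open set of diffeomorphisms that cannot be approximated by diffeomorphisms with a homoclinic tangency or a heterodimensional cycle. The C¹ Palis conjecture [Pa] says that hyperbolic diffeomorphisms are dense in $\mathcal N$.

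**Previous results.** Pujals and Sambarino proved the conjecture for surfaces [PS1]. The main results in higher dimension are these.

- Bonatti–Gan–Wen [BGW] in dimension three, and Crovisier [Cr1] in general, proved the weak Palis conjecture.
- J. Yang [Ya] showed that, generically and far from tangencies, a nontrivial class accumulated by sources is a homoclinic class. Crovisier–Sambarino–D. Yang [CSY] proved partial hyperbolicity in that setting.
- Crovisier [Cr2] showed that the classes of a generic $f\in\mathcal N$ are partially hyperbolic with at most two one-dimensional center bundles.
- Crovisier and Pujals [CP], following [Pu], proved that a generic $f\in\mathcal N$ has finitely many hyperbolic attractors whose basins have dense union.

These results leave open the classes of saddle type, both aperiodic and homoclinic, already in dimension three.

**Theorem A.** *If $\dim M=3$, every $f\in\mathrm{Diff}^1(M)$ can be C¹-approximated by a hyperbolic diffeomorphism, or by one with a homoclinic tangency or a heterodimensional cycle.*

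**Theorem B.** *In any dimension, a generic $f\in\mathcal N$ has the following properties.*

1. *It has no aperiodic classes.*
2. *Every chain-recurrence class is hyperbolic, except possibly finitely many homoclinic classes with a dominated splitting $E^s\oplus E^c_1\oplus E^c_2\oplus E^u$ into four nonzero bundles, where both $E^c_i$ are one-dimensional and neither is uniformly contracted or expanded.*

**Corollary C.** *In any dimension, a diffeomorphism whose chain-recurrent set is partially hyperbolic with one-dimensional center can be C¹-approximated by a hyperbolic diffeomorphism or by one with a robust heterodimensional cycle.*

We do not exclude the exceptional classes in Theorem B. They are the only remaining obstruction to the conjecture in dimension at least four.

**Method.** We use a reduction due to Pujals, Bonatti and Crovisier; see [BC2, §1.2]. A nonhyperbolic class with one-dimensional center has two points on one strong stable leaf, and the task is to turn this into a heterodimensional cycle. This was done for quasi-attractors in [CP].

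We study pairs of nearby points that are almost aligned in the strong stable direction. If a pair minimizes a suitable energy, one of its points has a gap beside it in the center direction, and the gap persists along the backward orbit. A perturbation supported in these gaps pulls a strong stable leaf exponentially close to that orbit (Proposition 5.1). This excludes aperiodic classes. For homoclinic classes, it shows that some pairs are exponentially small compared with the length of a homoclinic orbit through one of their points. A shortcut argument, in the spirit of Pugh's closing lemma, then gives a contradiction.

## 2. Results that we use

A partially hyperbolic set $\Lambda$ has a *strong stable connection* if $W^{ss}(x)\cap\Lambda\ne\{x\}$ for some $x\in\Lambda$. Strong unstable connections are defined likewise. A chain-recurrence class has arbitrarily small *filtrating* neighborhoods $U^+\cap U^-$, where $f^{\pm1}(\overline{U^\pm})\subset U^\pm$.

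The following properties hold on a residual subset of $\mathcal N$, which we take invariant under $f\mapsto f^{-1}$.

**(G1)** All periodic orbits are hyperbolic. A class containing a periodic orbit is the homoclinic class of that orbit. Periodic orbits of equal index in one class are homoclinically related [BC1].

**(G2)** An aperiodic class is minimal. It has a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ into nonzero bundles with $\dim E^c=1$, and all its invariant measures have center exponent zero [Cr2, §0.2].

**(G3)** A homoclinic class other than a sink or source has a dominated splitting $E\oplus F$, where $\dim E$ is the index of its periodic orbits. The bundle $E$ is *thin trapped*: within a plaque family tangent to $E$ there are continuous families of plaques $\mathcal D_x$, of arbitrarily small diameter, with $f(\overline{\mathcal D_x})\subset\mathcal D_{f(x)}$.

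If $E$ is not uniformly contracted, then $E=E^s\oplus E^c_1$ is a dominated splitting with $E^s\neq0$ uniformly contracted and $\dim E^c_1=1$. In that case the class contains periodic orbits whose exponent along $E^c_1$ is negative and arbitrarily close to zero. The symmetric statements hold for $F$. Only finitely many classes have both $E$ and $F$ nonuniform. See [Cr2, §0.2] and [CP, §2].

**(G4)** An aperiodic class as in (G2) is a Hausdorff limit of nontrivial relative homoclinic classes [Cr1, Theorem B]. In particular, each of its neighborhoods contains a horseshoe.

**(G5)** A nonhyperbolic class with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$, $\dim E^c=1$, has both a strong stable and a strong unstable connection. Indeed, otherwise [BC2] puts the class in a locally invariant submanifold where $E^c$ is extremal. Smoothing and [PS2] then give hyperbolicity for generic $f$; see [CP, §2.7].

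We also use Wen's uniform version [We] of Hayashi's connecting lemma [Ha].

**Connecting lemma.** *For every neighborhood $\mathcal V$ of $f$ there are a neighborhood $\mathcal V_1\subset\mathcal V$ of $f$ and constants $L\ge1$, $\rho>1$, $r_*>0$ with the following property. Let $g\in\mathcal V_1$, and let $B=B(x,r)$, $r\le r_*$, be such that $\overline B,\dots,g^L(\overline B)$ are disjoint. Let $p,q$ lie outside their union. If the forward orbit of $p$ and the backward orbit of $q$ meet $B(x,r/\rho)$, then $q$ is on the forward orbit of $p$ for some $g'\in\mathcal V$ equal to $g$ outside that union.*

From now on $f$ satisfies (G1)–(G5). In §§3–5, $\Lambda$ is a class with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$ into nonzero bundles, with $\dim E^c=1$, such that all invariant measures on $\Lambda$ have center exponent at most zero.

## 3. A barrier around strong stable manifolds

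Fix neighborhoods $U_0$ of $\Lambda$ and $\mathcal V$ of $f$. We require that $\mathcal V$ is at positive distance from the complement of $\mathcal N$, and that compact invariant subsets of $U_0$ are partially hyperbolic, uniformly for $g\in\mathcal V$.

A *basic set* will mean a transitive, locally maximal hyperbolic set in $U_0$ with stable bundle $E^s\oplus E^c$. The next lemma is a form of Pujals' construction of cycles [Pu].

**Lemma 3.1.** *There is $\chi_0>0$ with the following property. If $g\in\mathcal V$ has a basic set $\Gamma$ containing a periodic orbit $Q$ with center exponent in $(-\chi_0,0)$, then*
$$W^u_g(Q)\cap W^{ss}_g(\Gamma)\subset\Gamma .$$

*Proof.* Suppose $z\in W^u(Q)\cap W^{ss}(b)$ with $b\in\Gamma$ and $z\notin\Gamma$. Choose a periodic point $q\in\Gamma$ close to $b$ whose orbit spends most of its time near $Q$. Its center exponent lies in $(-\chi_0,0)$. The unstable and strong stable manifolds of its orbit both pass close to $z$. Since the orbit of $z$ accumulates only on $\Gamma$, an arbitrarily small perturbation near $z$ makes them intersect. We may also make the map linear near the orbit of $q$, restoring the intersection in the same way.

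At each point of that orbit, use coordinates $(s,t,u)$ given by the splitting and compose with
$$(s,t,u)\longmapsto\bigl(s,\ t+2\chi_0\,t\,\varphi(\|(s,t,u)\|/r),\ u\bigr),$$
where $\varphi$ is a fixed bump function equal to $1$ near $0$. This perturbation has C¹-size $O(\chi_0)$, independently of $q$ and $r$. It preserves the intersection and makes $q$ repelling in the center direction.

After an arbitrarily small adjustment, the next periodic point $q^+$ on the center axis is attracting along that axis. The segment between $q$ and $q^+$ lies in $W^u(q)\cap W^s(q^+)$. As $r\to0$, the local unstable manifold of $q^+$ converges to the local strong unstable manifold of $q$. One more small perturbation near $z$ therefore closes a heterodimensional cycle. For small $\chi_0$ this contradicts the choice of $\mathcal V$. ∎

Call a periodic orbit in $U_0$ *weak* if its center exponent lies in $(-\chi_0,0)$. Let $\mathcal V_1,L,\rho$ be given by the connecting lemma. Let $P_j$ be the finite set of periodic points of $f$ of period at most $j$, and put $P=P_L$. Since these points are hyperbolic, there is $c_j>0$ such that
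$$d(x,f^ix)\ge c_j\min\{1,d(x,P_j)\}\qquad(1\le i\le j).\tag{3.1}$$

**Lemma 3.2 (barrier).** *There is $c_0>0$ with the following property. Let $\Gamma$ be a basic set of $f$ containing a weak orbit $Q$. Let $Z\supset\Gamma$ be a compact invariant set in which $W^u(Q)\cap Z$ is dense. If $g\in\mathcal V_1$ equals $f$ near $Z$, then*
$$d(a,W^{ss}_g(\Gamma))\ge c_0\,d(a,\Gamma\cup P)\qquad\text{for all }a\in Z.$$

*Proof.* Let $r=c\,d(a,\Gamma\cup P)>0$, with $c$ a small uniform constant. By (3.1), the iterates $g^i(\overline{B(a,r)})$, $0\le i\le L$, are disjoint. They are also disjoint from $\Gamma$. The ball $B(a,r/\rho)$ meets $W^u_g(Q)$.

Suppose that it also meets $W^{ss}_g(\Gamma)$. Apply the connecting lemma to a far backward iterate of a point of the first intersection and a far forward iterate of a point of the second. The resulting $g'\in\mathcal V$ equals $f$ near $\Gamma$ and has a point of $W^u_{g'}(Q)\cap W^{ss}_{g'}(\Gamma)$ outside $\Gamma$. This contradicts Lemma 3.1. ∎

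Call a weak orbit $Q$ *two-sided* if the following holds for each $p\in Q$ and each half-line of $E^c_p$. There are homoclinic points $h_i\to p$ of $Q$, asymptotically tangent to that half-line, such that $d(h_{i+1},p)/d(h_i,p)$ converges to a number in $(0,1)$.

**Lemma 3.3.** *A nontrivial basic set containing a weak orbit contains a two-sided weak orbit.*

*Proof.* Let $p$ be a weak point of period $\pi$ in the basic set. Let $h\in W^s_{loc}(p)$ be a homoclinic point in the basic set, close to $p$. Lemma 3.1, applied to the orbit of $p$, gives $h\notin W^{ss}(p)$. Strong stable leaves have codimension one in $W^s_{loc}(p)$. Hence the leaves of $h$, $f^{2\pi}h$, $f^{4\pi}h$ are distinct and occur in this order.

Take a weak periodic point $q$ of the basic set very close to $f^{2\pi}h$. By the local product structure, $W^s_{loc}(q)$ contains homoclinic points of the orbit of $q$ near $h$ and near $f^{4\pi}h$. They lie on opposite sides of $W^{ss}_{loc}(q)$. Their iterates under twice the period of $q$ give the required sequences. ∎

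## 4. Coordinates and strong pairs

Fix adapted norms on the three bundles [Go]. Given $\delta>0$, approximate the bundles and their norms within $\delta$ by smooth ones near $\Lambda$. Write vectors as $v=(s,t,u)$ and put $|v|=|s|+|t|+|u|$. This norm is equivalent to the Riemannian norm, uniformly in $\delta$.

Unless stated otherwise, the constants $C,c>0$ and those in $O(\cdot)$ depend only on $f$, $\Lambda$ and the choices in §3. In particular, **they do not depend on $\delta$**.

For nearby points $x,y$, let $y-x$ be the velocity at the midpoint of the geodesic $[0,1]\to M$ from $x$ to $y$. Thus $x-y=-(y-x)$ exactly. We compare vectors at nearby points using local frames adapted to the splitting.

Choose small filtrating neighborhoods $U'\Subset U\Subset U_0$ of $\Lambda$, and then $r_0>0$ much smaller than $d(U',\partial U)$. For points near $\overline U$ at mutual distances $O(r_0)$ we have
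$$y'-x=(y-x)+(y'-y)+O(\delta|y'-y|),\tag{4.1}$$
$$f(y)-f(x)=A_x(y-x)+O(\delta|y-x|).\tag{4.2}$$
The corresponding estimates hold for $Df$ and for $f^{-1}$. Here $A_x=A^s_x\oplus A^c_x\oplus A^u_x$. Writing $m(x)=|A^c_x|$, we have $m(y)=(1+O(\delta))m(x)$ and
$$\|A^s_x\|\le\lambda\min\{1,m(x)\},\qquad \|(A^u_x)^{-1}\|\le\lambda\min\{1,1/m(x)\},\qquad \|A_x^{\pm1}\|\le K.$$
The constants $\lambda<1$ and $K\ge2$ do not depend on $\delta$.

Put $\Pi_k(x)=m(f^{-1}x)\cdots m(f^{-k}x)$. Center exponents on $\Lambda$ are nonpositive. So, if $U$ is small enough, there is $B_\delta$ such that
$$\Pi_k(x)\le B_\delta e^{C\delta k}\tag{4.3}$$
along all orbit segments in $U$.

Call $(x,y)$ a *strong pair* if $y-x=(s,t,u)$ satisfies $0<|s|\le r_0/2$ and $|t|+|u|\le|s|$. Its *size*, *tilt* and *energy* are
$$\ell=|s|,\qquad \tau=\frac{|t|+|u|}{|s|},\qquad \psi(x,y)=\ell\,e^{\tau/\kappa}.$$
Here $\kappa>0$ is a small constant, fixed before $\delta$. All three quantities are symmetric in $x$ and $y$. By (4.2), the backward and forward images of a small strong pair satisfy
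$$(\lambda^{-1}-C\delta)\ell\le\ell_-\le2K\ell,\qquad \tau_-\le\lambda\tau+C\delta,\tag{4.4}$$
$$\ell_+\le(\lambda+C\delta)\ell,\qquad \tau_+\le K^2\tau+C\delta.\tag{4.5}$$

Until the end of §5, $Q\subset U'$ is a two-sided weak orbit and $Z$ is a compact invariant set with the following properties.

- **(Z1)** $Z$ contains the homoclinic class of $Q$, and $W^u(Q)\cap Z$ is dense in $Z$.
- **(Z2)** $f^{-1}(Z\cap U')\subset U'$.
- **(Z3)** If $a\in Z\cap U'$, $y\in Z$, and $y-a=(s,t,u)$ has norm at most $r_0$, then some $y'\in Z$ satisfies $y'-a=(s,t,0)+O(\delta|y-a|)$.

Homoclinic orbits of $Q$ lie in $U'$ and are transverse, by domination. So the closure of each one is contained in basic sets $\Gamma\subset Z$ arbitrarily close to it.

**Lemma 4.1.** *Let $q$ be a periodic point homoclinically related to $Q$, and let $R>0$. If $\ell$ is small enough, no strong pair in $Z$ of size $\ell$ has a point within $R\ell$ of $q$.*

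*Proof.* First, $W^{ss}(q)\cap Z=\{q\}$. Indeed, suppose $z$ is another point of this set. There is a basic set $\Gamma\subset Z$ containing $Q$ and $q$ but not $z$. For $q\in Q$ take $\Gamma=Q$, and otherwise build $\Gamma$ from heteroclinic orbits different from the orbit of $z$. Lemma 3.2 with $g=f$ and $a=z$ gives a contradiction.

Now suppose the lemma fails. Taking a suitable point from each offending pair gives $z_i\to q$ in $Z\setminus\{q\}$ such that the component of $z_i-q$ in the invariant space $E^s_q$ is at least a fixed fraction of $|z_i-q|$. Near $q$, the inverse return map preserves this cone and expands the $E^s_q$-component. Iterate $z_i$ backward until it leaves a fixed small ball, and pass to a limit. We obtain a point of $Z\setminus\{q\}$ whose forward orbit under the return map stays in the cone near $q$. This point lies in $W^{ss}(q)$, a contradiction. ∎

For a unit center vector $e$ at $a$ and $S\le r_0$, define the cone
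$$\mathcal C(a,e,S)=\{y:\ y-a=(s,te,u),\ 0<t<S,\ |s|+|u|<t/5\}.$$
Two-sidedness gives homoclinic points on both sides of each point of $Q$, at all small scales up to a bounded factor. Hence there is $c_Q>0$, depending on $Q$ and $\delta$, such that
$$\mathcal C(a,e,S)\cap Z=\emptyset\quad\Longrightarrow\quad d(a,Q)\ge c_QS.\tag{4.6}$$

## 5. Perturbing in the gaps

A strong pair $(b,a)$ in $Z\cap U'$ is *balanced* if:

1. $\psi(b,a)\le\psi(b,y)$ for every strong pair $(b,y)$ with $y\in Z$;
2. $\psi(f^{-1}b,f^{-1}a)\ge\psi(b,a)$;
3. $\psi(fb,fa)\ge\lambda^{1/2}\psi(b,a)$ whenever $(fb,fa)$ is a strong pair.

**Proposition 5.1.** *There are $\kappa,\varepsilon,N,R>0$ such that, for every sufficiently small $\delta$, there are $r_1,\ell_1\in(0,1)$, independent of $Q$ and $Z$, with the following property.*

*Let $(b,a)$ be a balanced pair of size $\ell\le\ell_1$ with $d(a,P_N)\ge R\ell$. Put*
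$$a_k=f^{-k}a,\qquad d_k=\frac{\ell e^{-\varepsilon k}}{\Pi_k(a)}.$$

**(a)** *For all $k\ge0$ we have $d(a_k,Q)\ge c_{Q,\delta}\,\ell e^{-C\delta k}$, where $c_{Q,\delta}>0$ does not depend on the pair.*

**(b)** *Let $b'\in W^s(Q)\cap W^u(Q)$ satisfy $|b'-b|\le\delta\ell$, and let $\beta$ be the closure of its orbit. If $d_j\le r_1$ for all $j\le k$, then*
$$d(a_k,\beta\cup P)\le Cd_k.$$

*Proof.* We choose $\kappa$ small, then $\alpha\ll\kappa$, and put $\varepsilon=\alpha/25$. We choose $N$ with $\frac23e^{-\varepsilon N/2}\le\frac1{10}$, then $R$ large, and finally $\delta\ll\alpha$.

**Step 1: the shape of the pair.** Write $a-b=(s,t,u)$ and $D=|t|$. Condition 2 and (4.4) give
$$(1-\lambda)\tau\le\kappa\log(2K)+C\delta.$$
Thus $\tau\le C\kappa$, and the forward image is a strong pair. Condition 3 and (4.5) give $\tau\ge c\kappa$.

By (Z3) at $b$, we can replace $a$ by a point for which the size is $(1+O(\delta))\ell$ and the tilt is $\tau-|u|/\ell+O(\delta)$. Condition 1 therefore gives
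$$|u|\le C\delta\ell,\qquad c\kappa\ell\le D\le C\kappa\ell.\tag{5.1}$$

**Step 2: empty cones.** Let $e_0=-t/D$ and $S_0=8D/5$. We claim that $\mathcal C_0=\mathcal C(a,e_0,S_0)$ misses $Z$.

Suppose $y\in Z$ lies in this cone at height $h$. Since $h<8D/5$, we have $|D-h|\le D-h/4$. By (4.1), replacing $a$ by $y$ decreases $|t|+|u|$ by at least
$$h/4-h/5-C\delta h\ge h/25,$$
and changes the size by at most $h/4$. So $\log\psi$ changes by at most $Ch/\ell-ch/(\kappa\ell)$. This is negative for small $\kappa$, contrary to condition 1.

Put $r_2=r_0/(10K)$ and $r_1=r_2/10$. Transport $e_0$ backward by the maps $A^c$ to unit vectors $e_j$ at $a_j$. Define
$$S_{j+1}=\min\Bigl\{r_2,\ \frac{e^{-C_1\delta}S_j}{m(a_{j+1})}\Bigr\},\qquad \mathcal C_j=\mathcal C(a_j,e_j,S_j).$$
If the constant $C_1$ is large enough, all these cones miss $Z$. Indeed, given $y\in Z\cap\mathcal C_{j+1}$, apply (Z3) at $a_{j+1}$ and then apply $f$. The resulting point of $Z$ has height less than $S_j$ over $a_j$. Its lateral part is at most $\lambda/5+C\delta$ times its height. It therefore lies in $\mathcal C_j$.

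By (4.3), $S_k\ge B_\delta^{-1}S_0e^{-C\delta k}$. Now (4.6) proves (a).

**Step 3: the perturbation.** Fix $k$ as in (b). For $0\le j\le k$, let $h_j=3S_j/4$ if $j<N$, and $h_j=S_j/5$ otherwise. For $x$ near $a_j$, write $x-a_j=(s,te_j,u)$ and set
$$T_j(x)=\max\bigl\{0,\ \min(t,h_j-t)-10(|s|+|u|)\bigr\}.$$
Extend $T_j$ by zero. These functions are uniformly Lipschitz, and $\{T_j>0\}\subset\mathcal C_j$. By (3.1) and the choice of $R$, the sets $\{T_j>0\}$ with $j<N$ are pairwise disjoint.

The other sets may overlap. We claim that *the orientations $e_j$ agree on every overlap*. Suppose instead that $T_i(x),T_j(x)>0$ with opposite orientations. Let $t,t'$ be the heights of $x$ over $a_i,a_j$. Each of $a_i,a_j$ then lies over the other at height $(1+O(\delta))(t+t')$, with lateral part at most $(1/10+C\delta)(t+t')$. At most one of $i,j$ is less than $N$, so
$$t+t'<(3/4+1/5)\max\{S_i,S_j\}.$$
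Thus one of $a_i,a_j$ lies in the cone of the other. This is impossible, since both belong to $Z$.

The orientations therefore define a smooth unit center field $e$ on $\Omega=\bigcup_j\{T_j>0\}$. The Lipschitz constant of $\max_jT_j$ is bounded independently of $k$. Approximate this function uniformly by a smooth $\Theta\ge0$ with compact support in $\Omega$ and $\|D\Theta\|\le C$. Take the error smaller than $D(2K)^{-k-1}/100$. Define $g$ by
$$g^{-1}(x)=f^{-1}\bigl(\exp_x(-\alpha\Theta(x)e(x))\bigr).$$
Since $\Theta\le r_0$, the term $\Theta\,De$ is bounded by $1$ when $r_0$ is small. So $g$ is $C\alpha$-close to $f$, and $g\in\mathcal V_1$ by the choice of $\alpha$. Moreover $g=f$ near $Z$.

**Step 4: pulling back a strong stable leaf.** We construct points $z_j\in W^{ss}_g(\beta)$, $0\le j\le k$, with $z_j-a_j=(0,t_je_j,u_j)$ and
$$D(2K)^{-j-1}\le t_j\le d_j,\qquad |u_j|\le\frac{t_j}{200},\qquad \frac{t_j}{S_j}\le\max\Bigl\{\frac1{10},\frac23e^{-\varepsilon j/2}\Bigr\}.\tag{5.2}$$
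We also require that the leaf through $z_j$ contains a graph of slope at most $C_2\alpha$ over the $s$-ball of radius $t_j$. Here $C_2$ is chosen so that $Dg^{-1}$ preserves the cone of this slope.

The local strong stable leaf of $b'$ for $g$ is a graph of slope at most $C_2\alpha$ and of radius much larger than $\ell$. By (5.1), it contains a point $z_0$ of the required form with $t_0=D+O(\alpha\ell)$ and $u_0=O(\alpha\ell)$. Since $\alpha\ll\kappa$, this starts the induction.

Given $z_j$, (5.2) implies $\min(t_j,h_j-t_j)\ge t_j/8$. Hence $T_j(z_j)\ge t_j/8-t_j/20$. As $\Theta(a_j)=0$, we obtain
$$t_j/20\le\Theta(z_j)\le Ct_j.$$
Write $m=m(a_{j+1})$. The $s$-component of $g^{-1}(z_j)-a_{j+1}$ is $O(\delta t_j)$. Move along the pulled-back graph to make this component zero, and call the resulting point $z_{j+1}$. Then
$$t_{j+1}=\frac{t_j-\alpha\Theta(z_j)}m+O(\delta t_j),\qquad |u_{j+1}|\le\frac{\lambda|u_j|}m+C\delta t_j.$$
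In particular,
$$(1-C\alpha)\,t_j/m\le t_{j+1}\le e^{-\varepsilon}t_j/m.$$
This gives the first two conditions in (5.2). For the third, if $S_{j+1}=r_2$, use $t_{j+1}\le d_{j+1}\le r_1$. Otherwise $t_{j+1}/S_{j+1}\le e^{-\varepsilon/2}t_j/S_j$. Finally, the pulled-back graph has radius at least $(\lambda^{-1}-C\alpha)t_j/m$, so it contains the required graph around $z_{j+1}$.

We have shown that $d(a_k,W^{ss}_g(\beta))\le Cd_k$. Apply Lemma 3.2 to basic sets $\Gamma\subset Z$ shrinking to $\beta$. This proves (b). ∎

## 6. There are no aperiodic classes

Suppose $\Lambda$ is an aperiodic class. Make the choices of §§3–5 for both $f$ and $f^{-1}$, with $\overline U$ disjoint from $P\cup P_N$. All center exponents on $\Lambda$ vanish, so we may also assume
$$\Pi_k(x)\ge B_\delta^{-1}e^{-C\delta k}\tag{6.1}$$
along orbit segments in $U$.

By (G5), $\Lambda$ has both kinds of strong connection. Iterating them gives strong pairs in $\Lambda$ of tilt $O(\delta)$ and arbitrarily small energy, for both $f$ and $f^{-1}$. Fix one such pair for each map, of very small energy.

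By (G4), there is a horseshoe in an arbitrarily small neighborhood of $\Lambda$. Replacing $f$ by $f^{-1}$ if necessary, we may assume that its center bundle is contracted. Its periodic orbits are weak, so Lemma 3.3 gives a two-sided weak orbit $Q$ in it. Since $\Lambda$ is minimal, $Q$ is Hausdorff close to $\Lambda$. Thus $Q$ contains a strong pair of very small energy.

Let $Z=\overline{W^u(Q)}$. Property (Z1) is clear, and (Z2) holds because $U'$ is filtrating. Likewise, the backward orbit of every point of $W^u(Q)\cap U$ stays in $U$. Such a point lies on a disc in $W^u(Q)$ of uniform size, with slope $O(\delta)$ over the $u$-direction. Passing to limits gives (Z3).

By Lemma 4.1, the sizes of strong pairs in $Q\times Z$ are bounded below. So some pair $(b,a)\in Q\times Z$ minimizes the energy. Its size $\ell$ is very small, $a\in U'$, and the pair is balanced. By (6.1),
$$d_k\le B_\delta\ell e^{-\varepsilon k/2}\le r_1\qquad\text{for all }k.$$
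Apply Proposition 5.1 with $b'=b$ and $\beta=Q$. For all large $k$,
$$c_{Q,\delta}\,\ell e^{-C\delta k}\le d(a_k,Q)\le CB_\delta\ell e^{-\varepsilon k/2}.$$
Since $\delta\ll\varepsilon$, this is a contradiction. Part 1 of Theorem B follows. ∎

## 7. Homoclinic classes with one-dimensional center

Suppose $\Lambda$ is a homoclinic class as in (G3), with $F=E^u$ uniformly expanded and $E=E^s\oplus E^c$ not uniformly contracted. By (G5), it has a strong stable connection. We derive a contradiction.

### 7.1 Preliminaries

All center exponents on $\Lambda$ are nonpositive. Indeed, an ergodic measure with positive center exponent would be supported on the homoclinic class of a periodic orbit of index $\dim E^s$ [Cr2, §1.1]. That orbit would lie in $\Lambda$, contrary to (G3).

So §§3–5 apply. By (G3) and Lemma 3.3, fix a two-sided weak orbit $Q\subset\Lambda$, and put $Z=\Lambda$. By (G1), Lemma 4.1 applies to every periodic point of $\Lambda$.

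Before choosing $\delta$, fix the following constants:

- $\chi\in(0,1)$, smaller than the absolute values of all Lyapunov exponents of $Q$ and of $P\cap\Lambda$;
- $\sigma=\min\{\varepsilon,\chi\}/10$;
- $\gamma\in(0,1/100)$ with $(2K)^{3\gamma}\le e^{\varepsilon/50}$, and $\gamma'=\sigma\gamma/(10\log K)$;
- an integer $J\ge1$ with $(2K)^3e^{-\varepsilon J/2}\le e^{-1}$.

Take $\delta$ small compared with all these choices.

For small $\varrho>0$, let $W^s_\varrho(Q)$ and $W^u_\varrho(Q)$ be the compact sets of points whose forward, respectively backward, orbit stays within $\varrho$ of $Q$. Define
$$n^+(x)=\min\{n\ge0:f^nx\in W^s_\varrho(Q)\},\qquad n^-(x)=\min\{n\ge0:f^{-n}x\in W^u_\varrho(Q)\},$$
with $\min\emptyset=\infty$.

Choose trapped plaques $\mathcal D_y$ of diameter much smaller than $\varrho$ and $r_0$, and of slope $O(\delta)$ over the $(s,t)$-directions. For close points $x,y\in\Lambda$, let
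$$[x,y]=W^{uu}_{loc}(x)\cap\mathcal D_y .$$
Its backward orbit stays close to that of $x$. By trapping, its forward orbit stays close to that of $y$. Hence, for a constant $m_0$,
$$n^-([x,y])\le n^-(x)+m_0,\qquad n^+([x,y])\le n^+(y)+m_0.\tag{7.1}$$
In particular, brackets of homoclinic points of $Q$ lie in $W^s(Q)\cap W^u(Q)\subset\Lambda$. By density and continuity, all brackets lie in $\Lambda$. After decreasing $r_0$, this proves (Z3). Properties (Z1) and (Z2) are clear.

**Lemma 7.1.** *After increasing $m_0$, the following holds for all $x\in\Lambda$ and $k\ge0$.*

1. *Some $x^*\in\Lambda$ has $n^-(x^*)\le k+m_0$ and $|x^*-x|\le\Pi_k(x)e^{C\delta k}$.*
2. *Some $x'\in\Lambda\cap W^{uu}_{loc}(x)$ has $n^+(x')\le k+m_0$, $n^-(x')\le n^-(x)+m_0$ and $|x'-x|\le\lambda^{k/2}$.*

*Proof.* Fix a finite, sufficiently dense set of homoclinic points. For the first statement, choose $h$ in this set near $f^{-k}x$ and put $x^*=f^k[h,f^{-k}x]$. The displacement stays in the trapped plaques, where each iteration multiplies its norm by at most $(1+C\delta)m$. For the second, choose $h$ near $f^kx$ and put $x'=f^{-k}[f^kx,h]$. ∎

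Let $\Lambda_n=\{x\in\Lambda:n^-(x)\le n\}$. This set is compact, and $f^{-1}\Lambda_n\subset\Lambda_n$ and $f\Lambda_n\subset\Lambda_{n+1}$.

**Lemma 7.2.** *For each $n$, the sizes of strong pairs in $\Lambda_n\times\Lambda$ are bounded below.*

*Proof.* Otherwise, use (4.4) to iterate smaller and smaller pairs backward until their size lies in $[\ell_*/2K,\ell_*]$, for a fixed small $\ell_*$. The number of iterations tends to infinity, so the first points of the resulting pairs tend to $Q$. This contradicts Lemma 4.1. ∎

Let $\psi_n>0$ be the minimum energy of a strong pair in $\Lambda_n\times\Lambda$, or $\infty$ if there is none. The sequence $\psi_n$ is nonincreasing. It tends to zero, because $\Lambda$ has a strong stable connection and $\bigcup_n\Lambda_n$ is dense in $\Lambda$.

### 7.2 Some pairs are exponentially small

**Proposition 7.3.** *We have $\liminf_{n\to\infty}\frac1n\log\psi_n<0$.*

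*Proof.* Suppose that $\psi_n=e^{-o(n)}$. Call $n$ *good* if $\psi_{n+1}\ge\lambda^{1/2}\psi_n$.

**Claim.** *There are $B,\sigma'>0$ such that every large good $n$ admits $n'\le(1-\gamma/2)n$ with*
$$\psi_{n'}\le(1+Be^{-\sigma'n'})\,\psi_n.\tag{7.2}$$

The claim gives a contradiction. By subexponential decay, every interval $[n_0,(1+\gamma/2)n_0]$ with $n_0$ large contains a good integer. So every large $n_0$ admits $n'<n_0$ with $\psi_{n'}\le(1+Be^{-\sigma'n'})\psi_{n_0}$. Iterate this until the index falls below a fixed threshold. Since $\prod_j(1+Be^{-\sigma'j})<\infty$, the sequence $\psi_n$ is bounded away from zero, which is false.

To prove the claim, let $(b,a)\in\Lambda_n\times\Lambda$ realize $\psi_n$. This pair is balanced. Its size satisfies $\ell\to0$ and $\ell=e^{-o(n)}$. By Lemma 4.1, Proposition 5.1 applies. The tilt is at most $C\kappa$. Hence moving either point by $\xi\ell$, with $\xi$ small, gives a strong pair of energy at most $(1+C\xi/\kappa)\psi_n$.

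Put $w=\lfloor\gamma n\rfloor$. Let $k\le\infty$ be the first integer such that
$$\Pi_k(a)\le\ell e^{-\sigma k}/r_1.\tag{7.3}$$
Since $\Pi_k\ge K^{-k}$, we have $k\to\infty$ as $n\to\infty$.

*Case 1: $k\le n/2$.* Lemma 7.1 gives $a^*\in\Lambda_{k+m_0}$ within $\ell e^{-\sigma k/2}/r_1$ of $a$. The energy is symmetric, so the pair $(a^*,b)$ proves (7.2) with $n'=k+m_0$.

*Case 2: $\Pi_w(f^{-i}b)<e^{-\sigma w/4}$ for some $0\le i\le n-2w$.* By (4.3), $\Pi_{i+w}(b)\le B_\delta e^{C\delta n-\sigma w/4}$. Lemma 7.1 gives $b^*\in\Lambda_{n-w+m_0}$ with
$$|b^*-b|\le e^{-\sigma w/8}\le\ell e^{-\sigma w/16}.$$
The pair $(b^*,a)$ proves (7.2) with $n'=n-w+m_0$.

It remains to show that one of these cases occurs. Assume that neither does.

By Lemma 7.1, there is $b'\in\Lambda\cap W^{uu}_{loc}(b)$ within $\delta\ell$ of $b$, with
$$n^-(b')\le n+m_0,\qquad n^+(b')=o(n).$$
Let $\beta$ be the closure of its orbit. Proposition 5.1(a) gives
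$$d(a_j,Q)\ge e^{-\zeta n}\qquad(0\le j\le(J+3)n),\tag{7.4}$$
where $\zeta>0$ is as small as we wish, by the choice of $\delta$.

For $j<k$, the definition of $k$ gives $d_j\le r_1e^{-\varepsilon j/2}$. By Proposition 5.1(b), each $j$ in
$$I=\{j\in\mathbb N:\ n/8\le j\le\min(k-1,Jn)\}$$
admits $x_j\in\beta\cup(P\cap\Lambda)$ with $|x_j-a_j|\le Ce^{-\varepsilon j/2}$. By the choice of $\gamma$, the first $3w$ backward iterates of $x_j$ and $a_j$ remain $e^{-\varepsilon n/30}$-close.

Say that $j$ has *periodic type* if $x_j\in P\cup Q$. In that case the choice of $\chi$ gives
$$\Pi_w(a_j)\le e^{-9\sigma w}.\tag{7.5}$$

Otherwise $j$ has *homoclinic type*, and $x_j=f^{-i}b'$ for some $i\in\mathbb Z$. We then have
$$-\gamma'n\le i\le n-2w\qquad\text{and}\qquad j\ne Jn.\tag{7.6}$$
Indeed, each possible failure contradicts (7.4):

- If $i<-\gamma'n$, then $x_j$ is within $e^{-\chi\gamma'n/2}$ of $Q$. So $a_j$ is too close to $Q$.
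- If $i>n-2w$, then $f^{-3w}x_j$ is within $e^{-\chi\gamma n/2}$ of $Q$. So $a_{j+3w}$ is too close to $Q$.
- If $i\ge-\gamma'n$ and $j=Jn$, then $a_{j+3n}$ is within $Ce^{-n}$ of $f^{-i-3n}b'$, which is within $e^{-\chi n/2}$ of $Q$.

Shifting the base point by one iterate changes $\Pi_w$ by a factor of at most $K^2$. Also, the backward orbits of $b$ and $b'$ stay close. So (7.6) and the failure of Case 2 give, for homoclinic type,
$$\Pi_w(a_j)\ge K^{-2\gamma'n}e^{-\sigma w/4-C\delta w}\ge e^{-2\sigma w/3}.\tag{7.7}$$

The numbers $\Pi_w(a_j)$ and $\Pi_w(a_{j+1})$ differ by a bounded factor. By (7.5) and (7.7), all $j\in I$ therefore have the same type.

If the type is periodic, cut $[n/8,n/2]$ into blocks of length $w$. Estimates (7.5) and (4.3) give $\Pi_{\lfloor n/2\rfloor}(a)\le e^{-3\sigma n}$. Since $\ell=e^{-o(n)}$, this forces $k\le n/2$, a contradiction.

If the type is homoclinic, then $Jn\notin I$ by (7.6). So $k\le Jn$ and $k-w\in I$. The minimality of $k$ in (7.3) gives
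$$\Pi_w(a_{k-w})=\frac{\Pi_k(a)}{\Pi_{k-w}(a)}<e^{-\sigma w},$$
contrary to (7.7). This proves the claim and the proposition. ∎

### 7.3 The shortcut

For $b\in W^s(Q)\cap W^u(Q)$, put $\nu(b)=n^-(b)+n^+(b)$.

By Proposition 7.3, there are arbitrarily large $n$ for which a pair realizing $\psi_n$ has size $\ell$ exponentially small in $n$. Its tilt is at most $C\kappa$, by comparison with its backward image. Use Lemma 7.1 to replace its first point by a homoclinic point within $\delta\ell$. We obtain arbitrarily small strong pairs $(b,z)$ in $\Lambda$ with $\nu(b)\le A\log(1/\ell)$, for a fixed $A$.

Put $\theta=1/(2A)$. For every $\eta>0$, there is therefore a strong pair $(b,z)$ in $\Lambda$ with $b\in W^s(Q)\cap W^u(Q)$ and
$$\ell e^{\theta\nu(b)}\le\eta.\tag{7.8}$$
Choose one with $\nu(b)$ minimal. We let $\eta\to0$, keeping every other constant fixed.

Iterate the pair backward a fixed number $j_0$ of times, so that its tilt is at most $C\delta$. This multiplies the size by at most $(2K)^{j_0}$ and increases $\nu$ by at most $j_0$. Denote the new pair again by $(b,z)$, its size by $\ell$, and the closure of the orbit of $b$ by $\beta$.

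The leaf $W^{ss}(b)$ passes within $C\delta\ell$ of $z$. Apply Lemma 3.2 with $g=f$ and basic sets shrinking to $\beta$. Since $\delta$ is small, some $y\in\beta\cup P$ satisfies $|y-z|\le\ell/100$. By Lemma 4.1, $y\notin P\cup Q$. So $y=f^ib$ for some $i\ne0$.

As $\eta\to0$, we have $|i|\to\infty$, by (3.1) and Lemma 4.1. We now remove the part of the orbit between $b$ and $y$.

*If $i<0$*, put $b^*=[y,b]$ and $z^*=b$. By (7.1),
$$\nu(b^*)\le\nu(b)-\min\{|i|,n^-(b)\}+2m_0.$$
Here $n^-(b)\to\infty$, by Lemma 7.2.

*If $i>0$*, put $b^*=[b,y]$ and $z^*=y$. Then
$$\nu(b^*)\le\nu(b)-\min\{i,n^+(b)\}+2m_0.$$
Here $n^+(b)\to\infty$. Indeed, suppose it stays bounded along a subsequence. Then $y$ tends to $Q$, and so does $b$. Hence eventually $b\in W^s_\varrho(Q)$ and $d(y,Q)\le\frac12d(b,Q)$. This gives $d(b,Q)\le2d(b,y)\le C\ell$, contrary to Lemma 4.1.

In both cases $b^*\in W^s(Q)\cap W^u(Q)$, the pair $(b^*,z^*)$ is a strong pair in $\Lambda$ of size at most $2\ell$, and $\nu(b)-\nu(b^*)\to\infty$. For small $\eta$, this pair satisfies (7.8) and has smaller $\nu$ than the minimal pair. This is the desired contradiction. ∎

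## 8. Proofs of the main results

**Theorem B.** Part 1 is proved in §6. By §7, applied to $f$ and $f^{-1}$, no homoclinic class has exactly one of the bundles $E,F$ nonuniform. Part 2 now follows from (G3). ∎

**Theorem A.** In dimension three there is no splitting into four nonzero bundles. So every chain-recurrence class of a generic $f\in\mathcal N$ is hyperbolic. A hyperbolic class is locally maximal and has small filtrating neighborhoods, so it is isolated in the chain-recurrent set. By compactness there are finitely many classes, and $f$ is hyperbolic. Thus hyperbolic diffeomorphisms are dense in $\mathcal N$. ∎

**Corollary C.** The hypothesis is C¹-open and excludes homoclinic tangencies. It also excludes the exceptional classes of Theorem B, since by (G3) these have periodic Lyapunov exponents approaching zero in two different positions of the spectrum. So the diffeomorphism is approximated either by hyperbolic ones or by ones with a heterodimensional cycle. The indices in such a cycle differ by one. By [BD], it can be perturbed to give a robust heterodimensional cycle. ∎

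## References

[BC1] C. Bonatti, S. Crovisier, *Récurrence et généricité*, Invent. Math. 158 (2004), 33–104.

[BC2] C. Bonatti, S. Crovisier, *Center manifolds for partially hyperbolic sets without strong unstable connections*, J. Inst. Math. Jussieu 15 (2016); arXiv:1401.2452.

[BD] C. Bonatti, L. J. Díaz, *Robust heterodimensional cycles and C¹-generic dynamics*, J. Inst. Math. Jussieu 7 (2008), 469–525.

[BGW] C. Bonatti, S. Gan, L. Wen, *On the existence of non-trivial homoclinic classes*, Ergodic Theory Dynam. Systems 27 (2007).

[Cr1] S. Crovisier, *Birth of homoclinic intersections: a model for the central dynamics of partially hyperbolic systems*, Ann. of Math. 172 (2010); arXiv:math/0605387.

[Cr2] S. Crovisier, *Partial hyperbolicity far from homoclinic bifurcations*, Adv. Math. 226 (2011); arXiv:0809.4965.

[CP] S. Crovisier, E. R. Pujals, *Essential hyperbolicity and homoclinic bifurcations: a dichotomy phenomenon/mechanism for diffeomorphisms*, Invent. Math. 201 (2015); arXiv:1011.3836.

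[CSY] S. Crovisier, M. Sambarino, D. Yang, *Partial hyperbolicity and homoclinic tangencies*, J. Eur. Math. Soc. 17 (2015), 1–49.

[Go] N. Gourmelon, *Adapted metrics for dominated splittings*, Ergodic Theory Dynam. Systems 27 (2007), 1839–1849.

[Ha] S. Hayashi, *Connecting invariant manifolds and the solution of the C¹ stability and Ω-stability conjectures for flows*, Ann. of Math. 145 (1997), 81–137.

[Pa] J. Palis, *A global view of dynamics and a conjecture on the denseness of finitude of attractors*, Astérisque 261 (2000).

[Pu] E. R. Pujals, *On the density of hyperbolicity and homoclinic bifurcations for 3D-diffeomorphisms in attracting regions*, Discrete Contin. Dyn. Syst. 16 (2006), 179–226.

[PS1] E. R. Pujals, M. Sambarino, *Homoclinic tangencies and hyperbolicity for surface diffeomorphisms*, Ann. of Math. 151 (2000), 961–1023.

[PS2] E. R. Pujals, M. Sambarino, *Density of hyperbolicity and tangencies in sectional dissipative regions*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009), 1971–2000.

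[We] L. Wen, *A uniform C¹ connecting lemma*, Discrete Contin. Dyn. Syst. 8 (2002), 257–265.

[Ya] J. Yang, *Newhouse phenomenon and homoclinic classes*, arXiv:0712.0513.

Section numbers in citations refer to the arXiv versions.
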